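# Positive scalar curvature with torsion-free fundamental group: existence and the homotopy type of the space of metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a torsion-free group. We prove that a closed oriented manifold of positive scalar curvature represents zero in $H_*(B\Gamma;\mathbb Z)$ and, if it is spin, in connective $K$-homology $ko_*(B\Gamma)$. In dimensions $\ge5$ this determines which spin manifolds, and which oriented totally non-spin manifolds, with torsion-free fundamental group admit positive scalar curvature. We then prove the Ebert–Wiemeler conjecture on the space of such metrics for all torsion-free groups, in dimensions $\ge5$ (spin) and $\ge 9$ (oriented, totally non-spin).

## 1. Introduction

Write *psc* for positive scalar curvature and $\mathcal R^+(M)$ for the space of psc metrics on $M$. Ebert and Wiemeler [EW] start from the two basic questions of the subject: when is $\mathcal R^+(M)$ nonempty, and what is its homotopy type? We call $M$ *totally non-spin* if its universal cover is not spin.

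**Theorem A.** *Let $\Gamma$ be a torsion-free group, $M^n$ a closed oriented psc manifold, and $c:M\to B\Gamma$ a map. Then $c_*[M]=0$ in $H_n(B\Gamma;\mathbb Z)$. If $M$ is spin, then $c_*[M]_{ko}=0$ in $ko_n(B\Gamma)$.*

**Theorem B.** *Let $M^n$, $n\ge5$, be closed and connected, with torsion-free fundamental group $\Gamma$.*

1. *If $M$ is spin, it admits psc if and only if its class in $ko_n(B\Gamma)$ is zero.*
2. *If $M$ is oriented and totally non-spin, it admits psc if and only if its class in $H_n(B\Gamma;\mathbb Z)$ is zero.*

Crossing with $[S^1]$ is injective, so Rosenberg's $S^1$-stability conjecture follows for these manifolds: $M\times S^1$ admits psc only if $M$ does.

**Theorem C.** *Let $M_0,M_1$ be closed connected $n$-manifolds with fundamental group $\Gamma$, which may have torsion. Then $\mathcal R^+(M_0)\simeq\mathcal R^+(M_1)$ in each of these cases:*

1. *both are spin, $n\ge5$, and their classes in $ko_n(B\Gamma)$ agree;*
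2. *both are oriented and totally non-spin, $n\ge9$, and their classes in $H_n(B\Gamma;\mathbb Z)$ agree.*

Ebert and Wiemeler conjectured that, for $n\geq5$, a nonempty $\mathcal R^+(M)$ depends only on the normal 2-type of $M$ [EW, Conjecture C]. Theorems A and C immediately give the following.

**Theorem D.** *For every finitely presented torsion-free $\Gamma$, this conjecture holds for the normal 2-type $B\mathrm{Spin}\times B\Gamma$ when $n\ge5$, and for $B\mathrm{SO}\times B\Gamma$ when $n\ge9$.*

Lens spaces show that Theorem A fails for groups with torsion. We do not treat the other normal 2-types, or the non-spin case of Theorems C and D for $n\le8$.

### Previous results

- Theorem B for $\Gamma=1$ is due to Gromov–Lawson [GL] and Stolz [St1]. Its "if" direction, for every $\Gamma$, is the Stolz–Jung theorem [RS, F1]. Theorem C refines their reduction to $ko$-homology and homology, from existence to homotopy types.
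- OpenAI [O1] proved $c_*[M]=0$ *rationally*, for all groups. The codimension-two width theorem [O2] bounds the macroscopic dimension of the universal cover.
- Ma, Wang, Xie, Yu and Zhu [MWXYZ] proved vanishing in *periodic* $KO_n^\Gamma(\underline E\Gamma)$. This decides when the product of a spin manifold $M$ with some power of a Bott manifold admits psc. It does not decide the question for $M$: there are spin manifolds with torsion-free group and zero $KO$-class that admit no psc metric [DSS].
- In [EW] the conjecture is proved for simply connected manifolds, except non-spin ones of dimension 8. It is also proved for spin manifolds when $B\Gamma$ is stably a wedge of spheres and $\Gamma$ is torsion-free and satisfies the strong Novikov conjecture.

### Method

We study manifolds with a proper map $h$ to $\mathbb R^N$ for which
$$-4\Delta+\mathrm{scal}+|h|^2-2\|dh\|_1>0,$$
where $\|\cdot\|_1$ is the trace norm. This inequality makes a Callias operator invertible (compare [CZ]), and it passes to hypersurfaces of prescribed mean curvature. The main new result is Theorem 4.1: in dimension $\le N$, such an object can be *deformed to the empty one* while keeping the inequality. Obstruction theory then moves the fundamental class, together with the reason its index vanishes, into an $(n-1)$-complex. There $ko_n$ and $KO_n$ agree.

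Section 2 reproves the stretching theorem of [O1] in the form we need. Its ideas (slope-dependent forcing, switching off at small slopes, telescoping traces) come from [O1, O2] and go back to Schoen and Yau's use of Jang's equation [SY]. The parameter space of §5.1 follows [O1, MWXYZ]. Shielding the singular set of a minimizer is an idea found in [BW, O2]. Ours leaves the metric unchanged and works uniformly along a deformation.

### Conventions

The trace norm of a matrix is at least the sum of the trace norms of its diagonal blocks. Put $\Delta=\operatorname{div}\nabla$ and
$$S(g,t)=\mathrm{scal}_g+2\Delta t-|dt|^2,\qquad \operatorname{div}_tX=\operatorname{div}X-X(t).$$
For compactly supported $\xi$,
$$\int 4|d\xi|^2+\mathrm{scal}\,\xi^2=\int|2d\xi+\xi\,dt|^2+S(g,t)\xi^2 .$$
So $S(g,t)\ge w$ implies $-4\Delta+\mathrm{scal}\ge w$. Conversely, on a compact set the operator inequality gives a $t$ with $S(g,t)\geq w$ up to an arbitrarily small error. To see this, smooth $w$ and take $e^{-t/2}$ to be a first Dirichlet eigenfunction on each component of a larger domain.

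## 2. Graph deformations

Let $\tau$ be smooth on $[0,\infty)$, with $\tau(0)=0$, $\tau'>0$, $r\tau'(r)\le1+\tau(r)$, and $\tau'$ eventually constant. Given $g,t$ and a function $u$, put $s=|du|$, $\mathbf e=\nabla u/s$, and
$$\tan^2\theta=\tau(s^2),\quad \omega=-\log\cos\the\theta,\quad \nu=\sin\theta\,\mathbf e,\quad H=\operatorname{div}_t\nu,$$
$$g'=g+\tau(s^2)s^{-2}du^2,\qquad t'=t+\omega .$$
Then $\nu,g',t'$ are smooth, and $g'^{-1}=g^{-1}-\nu\otimes\nu$. A subscript $L$ refers to the level sets of $u$.

**Lemma 2.1.** *Where $du\ne0$,*
$$S(g',t')\ge S(g,t)+H^2+2\nu(H)+\mathbf e(\theta)^2+|d_L\omega|^2 .$$
*Consequently $S(g',t')\ge S(g,t)+H^2+2\nu(H)+|d\omega|_{g'}^2$ everywhere.*

*Proof.* Locally $g=e^{2\beta}du^2+g_L$ with $\beta=-\log s$. Put $K=\operatorname{div}_t\mathbf e$. The Gauss equation and the variation formula for mean curvature give
$$S=\mathrm{scal}_L+2\Delta_L(t-\beta)-|d_L(t-\beta)|^2-|d_L\beta|^2-|\mathrm{II}|^2-2\mathbf e(K)-K^2 .$$
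The deformation fixes $g_L$ and $t-\beta$, and multiplies $\mathbf e$ and $\mathrm{II}$ by $\cos\theta$. It replaces $\beta$ by $\beta+\omega$, and $K$ by $K'=K\cos\theta-\mathbf e(\theta)\sin\theta$.

We have $d_L\omega=-k\,d_L\beta$ with $k=s^2\tau'/(1+\tau)\in[0,1]$. Hence $|d_L\beta|^2-|d_L(\beta+\omega)|^2\ge|d_L\omega|^2$. Since $H=K\sin\theta+\mathbf e(\theta)\cos\theta$, we also have
$$H^2+K'^2=K^2+\mathbf e(\theta)^2,\qquad \mathbf e(K)=\nu(H)+\cos\theta\,\mathbf e(K')+\mathbf e(\theta)^2 .$$
Substitution gives the first inequality.

The second follows because $\cos\theta\,\mathbf e(\omega)=\sin\theta\,\mathbf e(\theta)$. It is trivial in the interior of $\{du=0\}$ and extends to the remaining points by continuity. ∎

Let $V$ cover a closed manifold. Write $C_b^\infty$ for tensors with all derivatives bounded, and assume metrics are uniformly equivalent to a lifted one.

**Lemma 2.2.** *Let $g,t,\psi\in C_b^\infty$. Let $J$ be a smooth function of $s^2$ with a positive lower bound. Let $F:(-\ell,\ell)\to\mathbb R$, $\ell\le\infty$, be a diffeomorphism with $F(0)=0$ and $\inf F'>0$. Then*
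$$H=J\cdot F(u-\psi)$$
*has a unique solution $u\in C_b^\infty$. It depends smoothly on the data, and $u=0$ if $\psi=0$.*

*Proof.* In maximum principle arguments we may assume that suprema are attained, by translating in the universal cover and passing to a limit. Uniqueness then follows from $F'>0$.

For existence, use the continuity method with $\sigma\psi$, $0\le\sigma\le1$. The linearization is elliptic, and its zeroth-order coefficient $-JF'$ is uniformly negative. It is therefore invertible on bounded Hölder spaces, which gives openness and smooth dependence.

At a maximum of $u-\sigma\psi$ we have $H\le C$, and at a minimum $H\ge-C$. So $u-\sigma\psi$ stays in a fixed compact subset of $(-\ell,\ell)$.

At a maximum of $s$ with $s\ge1$ we have $\nabla_{\mathbf e}du=0$. Differentiate the equation along $\mathbf e$. The second-order coefficients are $O(1/s)$, and commuting derivatives produces curvature terms $O(s)$. Hence $\mathbf e(H)\le C$. Also $\mathbf e(J)=0$, so $JF'\cdot(s-\sigma\mathbf e(\psi))\le C$, which bounds $s$. The equation is now uniformly elliptic, and interior estimates [GT, Chapters 6 and 13] bound all derivatives. ∎

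**Proposition 2.3 (stretching, after [O1]).** *Let $g_0$ be a lifted metric on $V^n$. Let $(\varphi_i)$ be a finite ordered list in $C_b^\infty$ with $|d\varphi_i|\le L_0$, of which at most $q\ge8$ are not identically zero. For every $\eta>0$ there are $g\ge g_0$, $t$ and $\varphi_i'$ with*
$$|\varphi_i'-\varphi_i|<\tfrac14,\qquad |d\varphi_i'|_g\le\eta,\qquad S(g,t)\ge \mathrm{scal}_{g_0}-C_nL_0^2\log q .$$
*For fixed $L_0,q,\eta$ the construction depends smoothly on the list and is equivariant under deck transformations.*

*Proof.* Put $a=1/q$ and $\alpha=1/\log q$. Take $\tau$ with $a^2\le\tau'\le16$, $\tau'=a^2$ on $[0,\frac1{64}]$ and $\tau'=16$ on $[\frac1{32},\infty)$. Then $1+\tau(r)\ge16r$. So $\tau$ is admissible and $|du|_{g'}\le\frac14$ for every $u$.

*One step.* Suppose $g\ge g_*$ and $|d\psi|_{g_*}\le1$. Put $m=\sin\theta$ and $k=\pi/(2\ell)$. Apply Lemma 2.2 with
$$J=(m^2+a^2)^{(1-\alpha)/2},\qquad F(x)=(2k/\alpha)\tan kx .$$
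Then $|u-\psi|<\ell$. Moreover
$$m\le J\le3(m+a),\qquad |mJ_\theta|\le(1-\alpha)J,\qquad F'=2k^2/\alpha+\alpha F^2/2 .$$
Completing the square in $\mathbf e(\theta)$ in Lemma 2.1 gives
$$S(g',t')-S(g,t)\ge\alpha J^2F^2+2mJF'\cdot(s-\mathbf e(\psi)).$$

Let $b=|\mathbf e|_{g_*}\le1$, so $\mathbf e(\psi)\le b$. The right side is nonnegative if $s\ge b$, and it is always at least $-4k^2mJ/\alpha$. If $s\le\frac18$, then $m\le a$. If $\frac18<s<b$, then $m^2\le64m^2b^2$. Since $m^2b^2=\operatorname{tr}_gg_*-\operatorname{tr}_{g'}g_*$, we obtain everywhere
$$S(g',t')-S(g,t)\ge-C\ell^{-2}\log q\,\big(\operatorname{tr}_gg_*-\operatorname{tr}_{g'}g_*+1/q\big).$$

*One pass.* Suppose all functions in the list have gradient at most $L$ for the current metric $g_*$. Treat them in order, taking $\psi=\varphi_i/L$ and replacing $\varphi_i$ by $Lu$. Zero functions change nothing. Afterwards all gradients are at most $L/4$, and each function has moved by less than $L\ell$. The traces telescope, so $S$ has dropped by at most $C(n+1)\ell^{-2}\log q$.

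Now perform passes $j=0,1,\dots$ with $L=4^{-j}L_0$ and $\ell=2^j/(8L_0)$, until the gradients are at most $\eta$. Summing the two geometric series gives the result. ∎

## 3. Positive families

For a map $h$ to $\mathbb R^N$, put
$$\Pi(h)=|h|^2-2\|dh\|_1,\qquad Q(g,h)=-4\Delta+\mathrm{scal}+\Pi(h).$$

**Definition 3.1.** A *positive family of type $(D,N)$* over a manifold $B$ consists of a submersion $\pi:E\to B$ with $D$-dimensional fibres without boundary, a fibrewise metric $g$, and a smooth *proper* map $h:E\to\mathbb R^N$. We require constants $C$ and $0<\varepsilon\le\frac12$ such that, on every fibre,
$$|dh|\le C(1+|h|)^{3/2},\qquad Q(g,h)\ge\varepsilon(1+|h|^2)\ \text{ on }C_c^\infty .\tag{1}$$
A *datum* is a positive family over a point. A *concordance* is a positive family over $B\times[0,1]$. *Null-concordant* means concordant to the empty family.

Fibres may be incomplete or empty. They are always oriented or spin, and all constructions below carry this structure along. The zero set of a generic perturbation of $h$ defines a class $z(E,h)$ in the oriented or spin bordism of $B$. It is invariant under concordance.

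**Stabilization** replaces $(E,g,h)$ by $(E\times\mathbb R,\,g+dz^2,\,(h,\kappa z))$, with $\kappa>0$. It adds $-4\partial_z^2+\kappa^2z^2-2\kappa$ to $Q$. This operator has lowest eigenvalue $0$, so it dominates $\delta(\kappa^2z^2-2\kappa)$ for $0\le\delta\le1$. Thus stabilization preserves positivity, is independent of $\kappa$ up to concordance, and preserves $z(E,h)$.

**Cutting.** Split the components as $h=(f,f_0)$, and let $a\ge1$ be a function. Put
$$y=a|f|,\qquad \gamma(a)=1-1/a+\varepsilon/a^2 .$$
The function $\gamma$ increases from $\varepsilon$ to $1$. Wherever $\|df\|_1\le\frac12|f|^2+C_0$, the triangle inequality gives
$$\Pi(af,f_0)\ge\Pi(h)-\varepsilon|f|^2+\gamma(a)y^2-2y|d\log a|-2C_0(a-1).\tag{2}$$

To *cut $f$ along* a function $0\le\chi\le1$ is to take $a=(1-\chi)^{-2}$ on $\{\chi<1\}$. Suppose that
$$\|df\|_1\le\tfrac12|f|^2\quad\text{and}\quad|d\chi|\le\varepsilon|f|/8\qquad\text{on }\operatorname{supp}\chi.\tag{3}$$
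Then $|d\log a|\le\varepsilon y/4$. By (2), cutting preserves the second inequality of (1), with $\varepsilon/2$ in place of $\varepsilon$. The same holds for the pointwise inequality $S(g,t)+\Pi(h)\ge\varepsilon(1+|h|^2)$, with $t$ unchanged.

**Truncation at $\rho$** is cutting all of $h$ along $\chi=\chi_0(|h|/\rho)$. Here $\chi_0$ is a fixed function that vanishes on $[0,1]$ and equals $1$ exactly on $[2,\infty)$. By (1), condition (3) holds once $\rho$ is large in terms of $\varepsilon$, $C$ and $D$. Cutting along $\sigma\chi$, $0\le\sigma\le1$, is then a concordance to the truncation. This has three consequences.

- **(T1)** After truncation, $\pi(E)$ lies in a compact subset of the original $\pi(E)$.
- **(T2)** Two data with constants $(\varepsilon,C)$ whose parts $\{|h|<2\rho\}$ agree are concordant.
- **(T3)** Let $(V,g,h)$ and $(V_j,g_j,h_j)$ be data with common constants. Suppose $Y=\{|h|<3\rho\}$ embeds in $V_j$ with image containing $\{|h_j|\le2\rho\}$, and $(g_j,h_j)\to(g,h)$ in $C^2(Y)$. Then the data are concordant for large $j$.

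For (T3), interpolate linearly on $Y$ and truncate. The interpolants satisfy (1) with constants $(\varepsilon/2,2C)$, and we take $\rho$ large enough for these.

Adding a sufficiently small constant vector to $h$ is also a concordance.

## 4. Descent

**Theorem 4.1.** *Every datum $(V,g,h)$ of type $(D,N)$ with $D\le N$ is null-concordant.*

We use the standard theory of sets that minimize a weighted perimeter plus a smooth volume term [Ma, Chapters 21, 26–28]. If the volume terms converge smoothly, such sets subconverge to a minimizer. Their boundaries converge locally in the Hausdorff sense, and smoothly with multiplicity one near regular points of the limit. The singular set is closed and has Hausdorff codimension at least $8$ in the ambient manifold.

*Proof.* We induct on $D$. If $D=0$, then (1) forces $h\ne0$, and cutting along the constants $\sigma\in[0,1]$ is a null-concordance. Let $D\ge1$ and write $h=(h_1,h')$. We show that the datum is concordant to the stabilization of a datum of type $(D-1,N-1)$, which completes the induction. The constant $\varepsilon$ will decrease finitely often, independently of the parameters $\lambda,\alpha$ below.

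**Step 1: preparing the ends.** Let $\chi$ be the truncation function and $V_0=\{|h|\le2\rho\}$. Choose a compact domain $V_1$ containing $V_0$ in its interior. Choose $\chi_1,\chi_2\in C_c^\infty(V\setminus V_0;[0,1])$ such that
$$h_1\ne0\text{ on }\operatorname{supp}\chi_1,\qquad h'\ne0\text{ on }\operatorname{supp}\chi_2,\qquad\max(\chi_1,\chi_2)=1\text{ on }\partial V_1 .$$
Take a compact domain $V_2$ containing all these sets in its interior, and a function $t$ with
$$S(g,t)+\Pi(h)\ge\varepsilon(1+|h|^2)\quad\text{on }V_2.\tag{4}$$
Extend $g$ and $t$ over the double $\hat V$ of $V_2$.

Now cut $h$ along $\sigma\chi$, where $(1-\sigma)^{-2}=\lambda$ is large, and call the result $h$ again. Outside $V_0$ this multiplies $h$ by $\lambda$. Inequality (4) persists with the *same* $t$, and the constants in (1) are independent of $\lambda$. We fix $\lambda$ large enough for Step 2; the requirements depend only on the choices already made.

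Extend $h_1$ smoothly over $\hat V$ and minimize
$$\int_{\partial\Omega}e^{-t}-\int_\Omega h_1e^{-t}\tag{5}$$
over sets $\Omega\subset\hat V$ of finite perimeter. After adding a small constant to $h_1$, the minimizer is unique. Indeed, the minimum is concave in the constant. Where it is differentiable, all minimizers have the same weighted volume, and unions and intersections of minimizers are minimizers.

Let $\Sigma=\partial\Omega$, possibly empty, and let $Z$ be its singular set inside $V_1$. Since $\dim Z\le D-8<N-1$, adding a small constant to $h'$ arranges that
$$h'\ne0\quad\text{on }Z.\tag{6}$$

**Step 2: a path of graphs.** Fix $0<\kappa\le\varepsilon/4$. On $\hat V\times\mathbb R$, rotate the pair $(h_1,\kappa z)$ into
$$p=h_1\sin\alpha+\kappa z\cos\alpha,\qquad \mathsf H=\kappa z\sin\alpha-h_1\cos\alpha,\qquad 0<\alpha\le\pi/2 .$$
Take $\tau(r)=r$ in Section 2. By Lemma 2.2, the equation $H=\mathsf H(x,u(x))$ has a unique solution $u_\alpha$. It is smooth in $\alpha$, and $u_{\pi/2}=0$. The maximum principle gives $|H|\le2\max|h_1|$.

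Let $g_\alpha=g+du_\alpha^2$ be the metric of the graph, and let $p_\alpha$ be the restriction of $p$ to the graph. The downward unit normal is $\mathbf n=(\nu,-\cos\theta)$. Since $\partial_z\mathsf H\ge0$, we have $\nu(H)\ge\mathbf n(\mathsf H)$. The block inequality for the trace norm gives
$$\|dh\|_1+\kappa=\|d(\mathsf H,p,h')\|_1\ge|\mathbf n(\mathsf H)|+\|d(p_\alpha,h')\|_{1,g_\alpha}.$$
Also $H^2+p_\alpha^2=h_1^2+\kappa^2u_\alpha^2$. Lemma 2.1 therefore yields, on $V_2$,
$$S(g_\alpha,t+\omega)+\Pi(p_\alpha,h')\ge S(g,t)+\Pi(h)+\kappa^2u_\alpha^2-2\kappa+|d\omega|^2_{g_\alpha}.\tag{7}$$

Next we need a barrier. Suppose $h_1\ge m$ on a small ball $B(x,r)$. The hemisphere $v=(r^2-d(x,\cdot)^2)^{1/2}$ has weighted mean curvature bounded by a constant $C_r$, independent of $\lambda$ and $\alpha$. It has infinite slope at the boundary, so $u_\alpha-v$ attains its minimum at an interior point $x'$. There $H\ge-C_r$, and $u_\alpha(x)\ge u_\alpha(x')$. Hence $\kappa u_\alpha(x)\sin\alpha\ge m\cos\alpha-C_r$, and so
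$$p_\alpha(x)\ge(m-C_r)/\sin\alpha .$$
The same argument applies with the opposite sign. Thus, for large $\lambda$,
$$|p_\alpha|\ge c\lambda/\sin\alpha\quad\text{on a fixed neighbourhood of }\operatorname{supp}\chi_1.\tag{8}$$

We also have $|h'|\ge c\lambda$ on $\operatorname{supp}\chi_2$, and $|dp_\alpha|_{g_\alpha},|dh'|_{g_\alpha}\le C\lambda$. So for large $\lambda$ condition (3) holds for the pairs $(p_\alpha,\chi_1)$ and $(h',\chi_2)$. On the open set $U=V_1\cap\{\chi_1<1,\chi_2<1\}$ put
$$f_0=p_\alpha/(1-\chi_1)^2,\qquad f=h'/(1-\chi_2)^2 .$$
By (4), (7) and (2),
$$S(g_\alpha,t+\omega)+\Pi(f_0,f)\ge\varepsilon(1+|f_0|^2+|f|^2)+|d\omega|_{g_\alpha}^2.\tag{9}$$
The triples $(U,g_\alpha,(f_0,f))$ form a smooth path of data with constants independent of $\alpha$. At $\alpha=\pi/2$ the constants are also independent of $\lambda$, and the part $\{|h|<c\lambda\}$ is unchanged. By (T2), these data are concordant to the original one.

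**Step 3: removing $Z$.** If $Z=\emptyset$, put $a=1$ and $U'=U$. Otherwise $D\ge8$. In this step gradients and Laplacians refer to $g_\alpha$, and all constants are independent of $\alpha$.

Cover $Z$ by finitely many $g$-balls $B(x_i,r_i)$, with $x_i\in Z$ and with $\mu=\sum r_i^{D-7}$ as small as we please. Let $\mathfrak d(x,x')$ be smooth, positive off the diagonal, and equal to the squared $g$-distance near it. Put
$$\varrho_i=(\mathfrak d(\cdot,x_i)+r_i^2)^{1/2},\qquad G=1+\sigma\sum_ir_i^{D-7}\varrho_i^{4-D},\qquad 0\le\sigma\le1 .$$
Let $\mathcal L=-\Delta+\langle dt,d\,\cdot\rangle$. The cometric $g^{-1}-\nu\otimes\nu$ has $g$-trace at least $D-1$, and the graphs have uniformly bounded mean curvature. So near $x_i$,
$$\mathcal L\varrho_i^{4-D}\ge(D-4)\varrho_i^{2-D}\big((D-1)-(D-2)-C\varrho_i\big).$$
Hence $\mathcal L\varrho_i^{4-D}\ge\varrho_i^{2-D}-C$ everywhere. For every $K$ there is therefore a constant $C_K$, independent of the cover, with
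$$\mathcal LG/G\ge K(1-1/G)-C_K\mu .$$

Put $t''=t+\omega-\frac12\log G$. Expanding $S$ gives
$$S(g_\alpha,t'')=S(g_\alpha,t+\omega)+\mathcal LG/G+\tfrac34|d\log G|^2+\langle d\omega,d\log G\rangle .$$
The term $|d\omega|^2$ in (9) absorbs the cross term, so
$$S(g_\alpha,t'')+\Pi(f_0,f)\ge\varepsilon(1+|f_0|^2+|f|^2)+\tfrac12|d\log G|^2+K(1-1/G)-C_K\mu .\tag{10}$$

We spend this gain on making $f$ infinite near $Z$. Choose a smooth function $\Phi$ on $[1,\infty)$ with
$$\Phi=1\text{ on }[1,2],\qquad 0\le G\Phi'/\Phi\le\tfrac12\sqrt{\gamma(\Phi)},\qquad\Phi(G)\ge G^{2/5}\text{ for large }G .$$
This is possible because $\gamma\ge\varepsilon$ and $\gamma\to1$.

By smoothing a maximum of bump functions, choose $0\le\chi_3\le1$ equal to $1$ near $Z$, with the following property. Each point of its support lies in some $B(x_i,2r_i)$ for which $|d\chi_3|_g\le2/r_i$ at that point. Set
$$a=\Phi(G)/(1-\sigma'\chi_3)^2 .$$
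First let $\sigma$ run from $0$ to $1$ with $\sigma'=0$. Then let $\sigma'$ run from $0$ to $1$ with $\sigma=1$.

For $\sigma=1$ we have $G\ge cr_i^{-3}$ on $B(x_i,2r_i)$, hence $\Phi(G)\ge cr_i^{-6/5}$ there. For small $\mu$, the support of $a-1$ lies in $\{G\ge2\}$, which lies in an arbitrarily small neighbourhood of $Z$. On that neighbourhood $|f|\ge\delta>0$ by (6), and $\|df\|_1\le\frac12|f|^2+C_0$ by (1). Since $r_i^{-1}=o(r_i^{-6/5})$, for small $\mu$ we get, with $y=a|f|$,
$$|d\log a|\le\tfrac12\sqrt{\gamma(a)}\,|d\log G|+\varepsilon y/16 .$$
Consequently
$$\gamma(a)y^2-2y|d\log a|-2C_0(a-1)+\tfrac12|d\log G|^2\ge\tfrac38\varepsilon y^2-2C_0y/\delta\ge\tfrac14\varepsilon y^2-C_1,$$
where $C_1$ does not depend on the cover.

Take $K=2C_1$, and then the cover so that also $C_K\mu\le\varepsilon/2$. By (2) and (10), throughout the deformation,
$$S(g_\alpha,t'')+\Pi(f_0,af)\ge\tfrac14\varepsilon(1+|f_0|^2+|af|^2).$$
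With the cover now fixed, $|da|\le Ca^{3/2}$, so the deformation is a concordance. It ends in data $(U',g_\alpha,(f_0,af))$, where $U'=U\cap\{\chi_3<1\}$ has closure disjoint from $Z$. The set $U'$, the map $af$ and the constants in (1) do not depend on $\alpha$.

**Step 4: the limit $\alpha\to0$.** The subgraph of $u_\alpha$ locally minimizes $\int_{\partial X}e^{-t}+\int_X\mathsf He^{-t}$ among sets $X\subset\hat V\times\mathbb R$. This follows by applying the divergence theorem to the $z$-independent field $-\mathbf n$ and using $\partial_z\mathsf H\ge0$.

Along a sequence $\alpha\to0$, the subgraphs converge to a local minimizer $X$ for $\mathsf H=-h_1$. It is preserved by downward translation. Its translates therefore converge, in the two directions, to locally minimizing cylinders with $\Omega_+\times\mathbb R\subset X\subset\Omega_-\times\mathbb R$. Comparison on long intervals shows that both $\Omega_\pm$ minimize (5). By uniqueness, $X=\Omega\times\mathbb R$.

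Thus over $\overline{U'}$, and at bounded height, the graphs converge smoothly to $\Sigma\times\mathbb R$. Also $p\to\kappa z$. By (8), $\Sigma$ misses $\operatorname{supp}\chi_1$. Hence $af$ is proper on the smooth manifold $\Sigma'=\Sigma\cap U'$.

The inequalities (1) pass to the limit $(\Sigma'\times\mathbb R,(\kappa z,af))$. Testing with $\xi(x)e^{-\kappa z^2/4}$ shows that $(\Sigma',af)$ is a datum. The limit is its stabilization.

For fixed $\rho$ and small $\alpha$, the set $\{|(f_0,af)|\le3\rho\}$ avoids $\operatorname{supp}\chi_1$ by (8). It lies at bounded height over a fixed compact subset of $U'$. So (T3) applies and gives the required concordance. ∎

### Families

**Lemma 4.2.** *A positive family of type $(D,N)$ over $\mathbb R^j$ with $D+j\le N$ is null-concordant after $j$ stabilizations.*

*Proof.* Choose a horizontal distribution, extend $g$ by zero on it, and put $g_L=g+L^2\pi^*db^2$. As $L\to\infty$, the scalar curvature of $g_L$ and $\|dh\|_{1,g_L}$ converge to their fibrewise values, uniformly on compact sets. Integrating (1) over the base shows that $(g_L,h)$ satisfies (1) on $\{|h|<3\rho\}$, with constants $(\varepsilon/2,2C)$, for all $L\ge L_0$.

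Truncate, and call the resulting total space $W$. Then $(W,g_L,h)$ is a datum of type $(D+j,N)$, with constants independent of $L\ge L_0$. Both $\pi$ and $d\pi$ are bounded on $W$.

For small $\kappa$, consider the family over $(b,\sigma)\in\mathbb R^j\times[0,1]$ with fibre, metric and map
$$\{(x,z)\in W\times\mathbb R^j:\pi(x)=b+\sigma z\},\qquad g+L_0^2dz^2,\qquad(h(x),\kappa z).$$
For $\sigma=0$ this is the stabilization. For $\sigma>0$ the fibre is isometric to $(W,g_{L_0/\sigma})$. So this is a concordance.

At $\sigma=1$ the fibre is $W$, with the map $(h,\kappa(\pi-b))$. Deform this map linearly to $(h,-\kappa b)$. Finally apply the null-concordance of $(W,h)$ from Theorem 4.1, keeping the components $-\kappa b$. ∎

**Proposition 4.3.** *A positive family of type $(D,N)$ over a triangulated manifold $B$ is, after stabilization, concordant to one that is empty over the $(N-D)$-skeleton.*

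*Proof.* Suppose the family is empty over the $(j-1)$-skeleton, with $j\le N-D$. By (T1), we may assume it lies over a compact set disjoint from that skeleton. This set meets finitely many open $j$-simplices. Choose disjoint thin tubular neighbourhoods $\mathbb R^j\times\mathbb R^k\ni(b,v)$ of them that miss the rest of the $j$-skeleton.

Pull the family back along a radial homotopy, so that it becomes independent of $v$ for $|v|\le2$. Stabilize, and apply the null-concordance of Lemma 4.2 over each core. Run it up to a time depending on $|v|$, equal to $1$ for $|v|\le1$ and to $0$ near $|v|=2$. By (T1) these changes take place over compact subsets of the tubes. The result is empty over the $j$-skeleton. ∎

## 5. Proof of Theorems A and B

### 5.1 The family of a psc manifold

**Proposition 5.1.** *Let $M,\Gamma,c$ be as in Theorem A, with $M$ connected. There are an open set $B\subset\mathbb R^N$ with $N\geq n$, a map $B\to B\Gamma$, and a positive family of type $(n,N)$ over $B$ whose class maps to $\pm[M,c]$.*

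*Proof.* Replace $\Gamma$ by the image of $\pi_1M$. Let $\tilde M$ be the corresponding cover, with base point $x_0$. For $R>\operatorname{diam}M$, let $\tilde K$ be the nerve of the balls $B(\gamma x_0,2R)$, $\gamma\in\Gamma$. Simplex stabilizers are finite, so $\Gamma$ acts freely. *This is the only use of torsion-freeness.*

The finite polyhedron $K=\tilde K/\Gamma$ has dimension at most $e^{CR}$. Embed it in $\mathbb R^N$ with $n\le N\le e^{C'R}$. Let $B$ be an open neighbourhood retracting to $K$, and $\tilde B\supset\tilde K$ its flat $\Gamma$-cover.

Choose $\delta>0$ such that $B$ contains the $10\delta$-neighbourhood of $K$, and every subset of $\tilde K$ of diameter at most $10\delta$ in $\tilde B$ lies in an open vertex star. Let $\iota:\tilde K\to\tilde B$ be an equivariant $\delta$-approximation of the inclusion that is smooth in the barycentric coordinates.

Let $B_0$ be the $3\delta$-neighbourhood of $K$. Cover $\overline{B_0}$, with multiplicity at most $N+1$, by finitely many open sets $O_i$ of diameter less than $\delta$. Choose $w_i\in C_c^\infty(O_i;[0,1])$ with $\max_iw_i=1$ on $B_0$. Choose lifts $\tilde O_i$, and vertices $\gamma_i$ whose open stars contain all points that $\iota$ maps within $\delta$ of $\tilde O_i$.

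Let $\varphi_\gamma$ be the translates of a bump function that equals $1$ on $B(x_0,R)$, is supported in $B(x_0,2R)$, and has gradient at most $2/R$. For each pair $(i,\gamma)$ with $d(\gamma x_0,\gamma_ix_0)\le4R$, define an invariant function on $\tilde M\times\tilde B$ by
$$\varphi_{i,\gamma}(x,y)=w_i(y)\varphi_{\gamma'\gamma}(x)\quad\text{for }y\in\gamma'\tilde O_i,$$
and by zero elsewhere. Call $\gamma'\gamma$ its *label* at $y$. For each $y$, at most $q=e^{C''R}$ of these functions are not identically zero.

Fix $R$ so large that $C_n(2/R)^2\log q\le\frac12\min\mathrm{scal}$. Apply Proposition 2.3 for each $y$. We obtain equivariant smooth families $g_y,t_y,\varphi'_{i,\gamma}$ with
$$S(g_y,t_y)\ge\tfrac12\min\mathrm{scal},\qquad|d\varphi'_{i,\gamma}|_{g_y}\le\eta,$$
where $\eta$ is still arbitrary.

Let $\zeta$ be a cutoff that is $0$ below $\frac14$ and $1$ above $\frac34$. Let $m(x,y)$ be the sum of the labels, weighted by $\zeta(\varphi'_{i,\gamma})$. A label $\gamma$ occurs only if $x\in B(\gamma x_0,2R)$. So when $m\ne0$, its normalization $\bar m$ to mass one is a point of $\tilde K$. Put
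$$E=\{(x,y)\in\tilde M\times\tilde B_0:\ m\ne0,\ d(\iota\bar m,y)<\delta\}/\Gamma,$$
$$v=\iota\bar m-y\in\mathbb R^N,\qquad h=v/(\delta^2-|v|^2)^2 .$$

For $(x,y)$ in this set, choose $i$ with $w_i(y)=1$, say $y\in\gamma'\tilde O_i$. Then $d(x,\gamma'\gamma_ix_0)<2R$. Hence some $\varphi_{i,\gamma}(x,y)$ equals $1$, and $m$ has mass at least $1$. It follows that $h$ is proper and that $|dh|\le C\eta(1+|h|)^{3/2}$, with $C$ independent of $\eta$. For small $\eta$ we therefore have a positive family.

Now deform $m$ linearly to $m_0(x)=\sum_\gamma\varphi_\gamma(x)\,\gamma$. The same argument shows that $h$ stays proper. At the end its zero set is the graph of $\iota\bar m_0:M\to B$, cut out transversally. This map classifies $\tilde M$, which proves the claim. ∎

### 5.2 The index

We use the families index theorem for Callias operators in the following form. Let $\pi:E\to B$ be a submersion with Riemannian spin fibres and Dirac operator $\mathsf D$. Let $\hat h:E\to\mathbb R^N$ be proper, with bounded fibrewise derivative. Let $\mathsf c$ be a self-adjoint Clifford action of $\mathbb R^N$ anticommuting with that of the tangent vectors. Then $\mathsf D+\frac12\mathsf c(\hat h)$ is an unbounded real Kasparov cycle over $C_0(B)$. Its class is $\pi_!$ of the pulled-back Bott class, which is Poincaré dual to the $KO$-class of the zero set of $\hat h$. See [CS, Ku] for the product formula and [Eb] for the analysis of such families.

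**Proposition 5.2.** *For a positive spin family over an open set $B\subset\mathbb R^k$, the class $z(E,h)$ vanishes in $KO_*(B)$.*

*Proof.* Put $T=\mathsf D+\frac12\mathsf c(h)$. By the singular value decomposition, the cross term in $T^2$ has norm at most $\frac12\|dh\|_1$. The Lichnerowicz formula, Kato's inequality and (1) give
$$\|T\phi\|\ge c\|(1+|h|)\phi\|$$
for compactly supported spinors $\phi$ on a fibre.

Let $w=(\rho^2+|h|^2)^{3/8}$. By (1), $\hat h=h/w$ is proper and has bounded derivative for the metric $w^2g$, which is therefore complete. By conformal covariance, the corresponding Callias operator is unitarily equivalent to $\hat T=w^{-1/2}Tw^{-1/2}$. We have $|d\log w|\le C\rho^{-1/2}(1+|h|)$. For large $\rho$ this gives
$$\|\hat T(w\phi)\|\ge\|T\phi\|-\tfrac12\big\||d\log w|\,\phi\big\|\ge c'\|w\phi\| .$$
So $\hat T$ is uniformly invertible, and its class vanishes. ∎

### 5.3 Conclusion

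*Proof of Theorem A.* We may assume $M$ is connected. Take the family of Proposition 5.1. By Proposition 4.3, we may replace it by a positive family over the complement $B'$ of the $(N-n)$-skeleton of $B$. So $[M,c]$ comes from a bordism class $z$ of $B'$.

The open set $B'$ deformation retracts to the dual $(n-1)$-skeleton. Hence $H_n(B';\mathbb Z)=0$, which proves the first assertion. In the spin case, $z$ vanishes in $KO_n(B')$ by Proposition 5.2. The cofibre of $ko\to KO$ has homotopy only in negative degrees, so $ko_n(B')\to KO_n(B')$ is injective. Thus $z$ vanishes in $ko_n(B')$. ∎

Theorem B follows from Theorem A and the Stolz–Jung theorem.

## 6. Proof of Theorem C

Fix the structure $\Theta=B\mathrm{Spin}\times B\Gamma$ or $B\mathrm{SO}\times B\Gamma$, and $n\ge5$. Call a $\Theta$-manifold *full* if its structure map is 2-connected. The manifolds in Theorem C are full.

Let $\mathcal N\subset\Omega_n^\Theta$ be the subgroup of classes $x$ such that $\mathcal R^+(M_0)\simeq\mathcal R^+(M_1)$ whenever $M_0,M_1$ are full and $[M_1]-[M_0]=x$. These spaces have CW type, so weak equivalences suffice. We must show that $\mathcal N$ contains the kernel of the map to $ko_n(B\Gamma)$, respectively $H_n(B\Gamma;\mathbb Z)$.

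### 6.1 Neutral cobordisms

Let $V^n$ be a compact $\Theta$-manifold with a psc metric $k$ on its boundary. Make $V$ full by interior surgeries. Let $\mathbf R(V,k)$ be the weak homotopy type of the space of psc metrics on the result that equal $k+dx^2$ near the boundary.

This type depends only on the bordism class of $V$ relative to the boundary. That is the cobordism theorem [EF, Theorem 1.5], whose proof uses only interior surgeries. It depends only on the isotopy class of $k$, because restriction to the boundary is a fibration [EF, Theorem 1.1].

Call a $\Theta$-cobordism $W:(P,k)\leadsto(P',k')$ between psc manifolds *neutral* if
$$\mathbf R(W\cup V,k)\simeq\mathbf R(V,k')\qquad\text{for all }V:P'\leadsto\emptyset .$$
No metric on $W$ is required. Cylinders between isotopic metrics are neutral, and so are composites of neutral cobordisms. The reverse of a neutral cobordism is neutral, because $W\cup W^{op}$ is bordant to a cylinder. A closed neutral manifold lies in $\mathcal N$.

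**Lemma 6.1.** *Let $A$ be a closed psc manifold. Let $W$ be the trace of a surgery replacing $A\times S^{i-1}\times D^j$ by $A\times D^i\times S^{j-1}$, where $i+j\ge5$. Suppose the psc metrics $k,k'$ agree outside these sets. Suppose that on them they are products of the metric of $A$ with round and torpedo metrics. Then $W$ is neutral.*

*Proof.* Reversing $W$ if necessary, assume $j\ge3$. Then $(W,P')$ is 2-connected, so $W\cup V$ is full if $V$ is.

By Chernysh's theorem for submanifolds with boundary [ER2, §2.2], the space $\mathcal R^+(W\cup V)_k$ is weakly equivalent to its subspace of metrics that are standard on the handle $A\times D^i\times D^j$. This is the space of psc metrics with fixed boundary values on the complement of the handle, a manifold with corners. Rounding the corner preserves the weak homotopy type [ER1, §2] and gives $\mathcal R^+(V)_{k'}$. ∎

**Lemma 6.2.** *Let $M^n$ be a closed $\Theta$-manifold that is a bundle with closed psc fibre and isometric structure group, over a base of dimension at least $5$. Then $[M]\in\mathcal N$.*

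*Proof.* Take a Morse function on the base. The preimage of a regular level has psc connection metrics with small fibres, and these are unique up to isotopy. Near a handle, take the connection trivial and the base metric standard. Passing the critical level is then the surgery of Lemma 6.1. ∎

We need the same argument for overlapping product structures. Let $A_1,\dots,A_r$ be closed psc manifolds. Suppose a bordism class dies in Baas's bordism theory with singularities $A_1,\dots,A_r$ [Ba]. A null-bordism is then a manifold with corners, with extra faces $\partial_i$ whose intersections $\bigcap_{i\in I}\partial_i$ are compatibly products with $A_I=\prod_{i\in I}A_i$.

Take compatible collar coordinates $t_i\in[0,1]$, equal to $1$ outside the collars. For small regular $\delta$, the closed manifold $M=\{\prod t_i=\delta\}$ represents the class. It is covered by the open sets $U_i=\{t_i<1\}$, with compatible decompositions
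$$\bigcap_{i\in I}U_i=A_I\times B_I .$$
On this set all the $t_j$ are independent of the factor $A_I$. Call $M$ a *local product* (compare [F1]).

**Lemma 6.3.** *If $M$ is a local product and every nonempty $B_i$ has dimension at least $5$, then $[M]\in\mathcal N$.*

*Proof.* Put $M_{(i)}=\{t_i=\min_jt_j\}$. Call a function or hypersurface *adapted* if, for each $i$, it is independent of the factor $A_i$ near $M_{(i)}$. Call a metric *adapted* if near each $M_{(i)}$ it is a warped product with fibre $A_i$. Adapted metrics on $M$, or on an adapted hypersurface, form a convex set. They exist, by patching product metrics with a partition of unity that depends only on the $t_j$.

Given an adapted metric, choose functions $\rho_i\in[0,1]$ of the $t_j$, equal to $1$ on $M_{(i)}$ and supported close to it. Multiply the $A_i$-part of the metric by $e^{-2T\rho_i}$. At every point some $\rho_i$ equals $1$, so the formula for multiply warped products gives
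$$\mathrm{scal}\ge ce^{2T}-CT^2 .$$
This is uniform over compact sets of choices. By convexity, every closed adapted hypersurface carries a preferred isotopy class of psc metrics. That class is preserved along smooth families of such hypersurfaces.

Next choose an adapted function $f$ with no critical point on any $M_{(i)}\cap M_{(j)}$, $i\ne j$, which elsewhere is Morse on the bases $B_i$, with distinct critical values. To do so, perturb by downward induction on $|I|$, near the set of points lying in exactly the $M_{(i)}$ with $i\in I$. Use functions pulled back from small balls in $B_I$. For $|I|\ge2$ this set has measure zero in $B_I$, so by Sard's theorem a generic perturbation has no critical point on it.

Near a critical manifold $A_i\times\{b\}$, only the factor $A_i$ imposes a condition. Let $f_*$ be its critical value, and let $\psi$ be a cutoff supported in a Morse chart and equal to $1$ near $b$. For small $\delta'$, the hypersurfaces
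$$\{f=f_*-\delta'+\sigma(1-\psi)\},\qquad 0\le\sigma\le2\delta',$$
form a smooth adapted family. The last one differs from $\{f=f_*+\delta'\}$ by $A_i$ times an ordinary surgery inside the chart. Choose the adapted metrics standard there. By Lemma 6.1, passing the critical level is neutral for the preferred metrics. Hence $M$ is neutral. ∎

### 6.2 The kernel

Below, $\mathbb{HP}^2$-bundles have structure group $P\mathrm{Sp}(3)$, and $\mathbb{CP}^2$-bundles have structure group $C_2\ltimes PU(3)$. The following classes lie in $\mathcal N$.

**(a) Spin case: all $\mathbb{HP}^2$-bundles.** For bases of dimension at least $5$, use Lemma 6.2. Over smaller bases the structure group reduces to $P(\mathrm{Sp}(2)\times\mathrm{Sp}(1))$, because $\mathbb{HP}^2$ is 3-connected. Such bundles have admissible splittings [EW, Theorem 3.1], so they lie in $\mathcal N$ by [EW, §2.2].

**(b) Oriented case, $n\ge9$: all $\mathbb{CP}^2$-bundles, and all $\mathbb{CP}^k$-bundles with $k\ge3$ and structure group $C_2$ acting by conjugation.** Use Lemma 6.2 for the first and [EW, Theorem 3.1] for the second.

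It suffices to prove that $\mathcal N$ contains the kernel after inverting $2$, and after localizing at $2$.

*Inverting $2$.* Both coefficient rings become $\mathbb Z[\frac12][x_1,x_2,\dots]$ with $|x_i|=4i$. In the spin case take $x_1=[K3]$ and, for $i\ge2$, take $x_i=[A_i]$ an $\mathbb{HP}^2$-bundle [KS]. In the oriented case take every $x_i=[A_i]$ a $\mathbb{CP}^2$-bundle [F2]. Killing the regular sequence $([A_i])$ gives $ko[\frac12]$, respectively $H\mathbb Z[\frac12]$; see [F1]. So every element of the kernel, multiplied by a power of $2$, is represented by a local product.

If $\dim B_i\le4$, then $U_i$ meets no other $U_j$, since an overlap requires $\dim A_i+\dim A_j\le n-1$. Thus $U_i$ is a closed manifold $A_i\times B_i$, covered by (a) or (b). Lemma 6.3 applies to the remaining components.

*At $2$, spin case.* Stolz [St2] proved that the transfer from $\Sigma^8\mathrm{MSpin}\wedge BP\mathrm{Sp}(3)_+$ to the fibre of $\mathrm{MSpin}\to ko$ is 2-locally split surjective. Smashing with $B\Gamma_+$ shows that the 2-local kernel consists of $\mathbb{HP}^2$-bundles. Apply (a).

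*At $2$, oriented case.* Let $I$ be the fibre of $\mathrm{MSO}\to H\mathbb Z$. Taking total spaces of $\mathbb{CP}^k$-bundles with structure group $C_2$ defines an $\mathrm{MSO}$-module map
$$T:\bigvee_{k\ge2\text{ even}}\Sigma^{2k}\mathrm{MSO}\wedge(BC_2)_+\longrightarrow I .$$
The mod 2 homotopy of $\mathrm{MSO}$ is Wall's algebra $\mathfrak W_*$. Its polynomial generators are such bundles, over bases whose $w_1$ has an integral lift ([Wa]; see [EW, §6.2]). Hence $T$ is onto on mod 2 homotopy.

Taking Bocksteins, $T$ hits all torsion in $\pi_*I$, which has exponent $2$. The classes $[\mathbb{CP}^{2i}]$ generate $\Omega_*^{\mathrm{SO}}\otimes\mathbb Z_{(2)}$ modulo torsion. So $T$ is also onto on 2-local homotopy.

There is a ring map $H\mathbb Z_{(2)}\to\mathrm{MSO}_{(2)}$ [TW]. Hence $I_{(2)}\simeq H\mathbb Z_{(2)}\wedge Y$ as a module, where $Y$ is a wedge of spheres and mod 2 Moore spectra. By the two surjectivity statements, $Y\to I_{(2)}$ lifts through $T_{(2)}$. The module extension of this lift splits $T_{(2)}$. Smash with $B\Gamma_+$ and apply (b).

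This proves Theorem C, and with it Theorem D. ∎
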